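\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\mfg}{\mathfrak{g}}
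\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}

\numberwithin{equation}{section}

\begin{document}

\title[Circle actions on quaternionic manifolds]{Circle actions on quaternionic manifolds with K\"ahler twistor space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact quaternionic manifold whose twistor space is K\"ahler is a Wolf space as soon as it admits a nontrivial circle action. We assume no quaternion-K\"ahler metric, no contact structure on the twistor space, and nothing about the fixed point set. In particular, the GKM graph of any GKM action on such a manifold is that of a torus action on a Wolf space.
\end{abstract}

\maketitle

\section{Introduction}

A quaternionic manifold is a manifold $M^{4n}$ with an almost quaternionic structure that is preserved by some torsion-free connection. Its twistor space $Z$ is a complex manifold of dimension $2n+1$ \cite{Sa86}. If $M$ is positive quaternion-K\"ahler, then $Z$ is K\"ahler and carries a holomorphic contact structure \cite{Sa82}. The LeBrun--Salamon conjecture \cite{LS} asserts that $M$ is then one of the symmetric spaces found by Wolf \cite{Wo}. Proofs of this conjecture, through the classification of contact Fano manifolds, have recently appeared in \cite{OAI, HLW}.

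In dimension four, rigidity does not depend on the metric: by Hitchin \cite{Hi}, the only compact self-dual conformal manifolds with K\"ahler twistor space are $S^4$ and $\CC P^2$. One would like to know to what extent the rigidity of the Wolf spaces, too, belongs to the quaternionic structure alone. Goertsches and Loiudice \cite{GL} approached this by torus actions of GKM type, for which they encoded an almost quaternionic structure in a labelled graph. Pantilie \cite{Pa} characterized $\HH P^n$ and $\Gr_2(\CC^{n+2})$ topologically among quaternionic manifolds with Fano twistor space. The results of \cite{OAI, HLW} do not apply here, because without the metric there is no contact structure to start from.

Our main result extends Hitchin's theorem to all dimensions in the presence of a single circle of symmetries.

\begin{theorem}\label{thm:main}
Let $M$ be a compact connected quaternionic manifold of dimension $4n\geq 8$ whose twistor space admits a K\"ahler metric. If $M$ admits a nontrivial circle action by quaternionic automorphisms, then $M$ is isomorphic, as a quaternionic manifold, to a Wolf space.
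\end{theorem}

Thus the quaternion-K\"ahler metric is part of the conclusion. As a consequence we obtain all GKM graphs in this setting, with no restriction on their faces (Corollary \ref{cor:gkm}). The K\"ahler hypothesis is necessary, as the homogeneous hypercomplex structure on $\SU(3)$ shows \cite{Jo}. We have not been able to remove the circle action.

The proof studies the source $Y\subset Z$ of the complexified action. In Section \ref{sec:circle} we show that vector fields of top weight extend from $Y$ to $Z$. This uses only the pairing of the weights observed in \cite{GL}. In Section \ref{sec:isolated} we deduce the theorem when $Y$ is a point. The main work is in Section \ref{sec:two}, which treats $\dim Y>0$. There, $Y$ is dominated by the blow-up of a projective space along a submanifold $B$. The almost quaternionic structure identifies certain holomorphic bundles on $B$ as smooth bundles, and a Lefschetz argument turns this into the statement that $B$ lies in a hyperplane. A theorem of Hwang and Mok \cite{HM} then produces a new symmetry.

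Several steps have predecessors in the contact case. Sections of a line bundle were extended from extremal fixed components by Buczy\'nski and Wi\'sniewski \cite{BW}. Contact Fano manifolds with reductive automorphism group of rank at least two and isolated extremal fixed points were classified by Occhetta, Romano, Sol\'a Conde and Wi\'sniewski \cite[Theorem 5.1]{ORSW1}, who also studied the flips attached to actions of bandwidth two \cite{ORSW2}. Passing to the submanifold fixed by the kernel of an extremal weight was used in \cite{DGLS} to show that a minimal counterexample to the LeBrun--Salamon conjecture has symmetry rank at most one. Our proof does not use the solution of that conjecture.

\section{Twistor spaces}\label{sec:twistor}

All manifolds are connected unless stated otherwise. We write $\PP(V)$ for the bundle of lines in $V$, and $\simeq$ for an isomorphism of smooth complex vector bundles. Line bundles are often written additively.

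By a \emph{twistor space} we mean a compact complex manifold $Z$ of dimension $2n+1$ with the following two structures:
\begin{itemize}
\item a smooth fibration $\pi:Z\to M$ whose fibres, the \emph{twistor lines}, are rational curves with normal bundle $\cO(1)^{2n}$;
\item a free antiholomorphic involution $\sigma$ preserving each fibre.
\end{itemize}
For $n\geq 2$ these data are equivalent to a quaternionic structure on $M$, and for $n=1$ to a self-dual conformal structure \cite{Sa86, PP}. We allow $n=0$.

Automorphisms and holomorphic vector fields are called \emph{real} if they commute with $\sigma$. The twistor lines form a connected component of the space of $\sigma$-invariant curves. Hence real vector fields preserve $\pi$, and correspond to infinitesimal automorphisms of $M$.

Let $L$ be the vertical tangent bundle, and let $\mathcal H=\pi^*TM$ with its tautological complex structure. Choose a quaternion-Hermitian metric on $M$. If $I\in Z$ is completed to a quaternionic basis $I,J,K$, then $\omega_J+i\omega_K$ is a nondegenerate complex bilinear form on $\mathcal H_I$, which depends on $J$ through a phase. This gives
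\begin{equation}\label{eq:pairing}
TZ\simeq L\oplus\mathcal H,\qquad \mathcal H\simeq\mathcal H^*\otimes L,\qquad \det TZ\simeq L^{n+1},
\end{equation}
equivariantly for any given compact group of automorphisms of $M$.

\begin{lemma}\label{lem:fano}
If $Z$ is K\"ahler, then $Z$ is Fano, and $L$ has a unique holomorphic structure. It is ample, and $-K_Z=(n+1)L$.
\end{lemma}

\begin{proof}
We have $H^2(Z,\RR)=\pi^*H^2(M,\RR)\oplus\RR c_1(L)$, and $\sigma^*$ acts on the summands by $1$ and $-1$. If $\omega$ is a K\"ahler form, so is $\omega-\sigma^*\omega$. Its class is a multiple of $c_1(L)$, and the multiple is positive since $L$ has degree two on twistor lines. So $Z$ is Fano and $\Pic Z=H^2(Z,\ZZ)$.
\end{proof}

\begin{theorem}[\cite{Hi} for $n=1$, {\cite[Theorem 2.2]{Pa}} for $n\geq2$]\label{thm:b2}
A Fano twistor space with $b_2(Z)>1$ is the twistor space of $\Gr_2(\CC^{n+2})$.
\end{theorem}

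This twistor space is the \emph{flag manifold}, a divisor of bidegree $(1,1)$ in $\PP^{n+1}\times\PP^{n+1}$, and $\sigma$ exchanges its two projections.

\begin{definition}
A holomorphic vector field on $Z$ is \emph{adapted} at $x\in Z$ if it is tangent to the twistor line through $x$, is nonzero at $x$, and vanishes to order at least two at $\sigma x$.
\end{definition}

\begin{example}\label{ex:flag}
A point of the flag manifold is a line spanned by a nilpotent element of rank one in $\mathfrak{sl}_{n+2}$. The element that represents $\sigma x$ generates a vector field adapted at $x$. This field is an eigenvector of every real automorphism fixing $x$.
\end{example}

\begin{lemma}\label{lem:adapted}
Let $e$ be adapted at $x$, and put $f=\sigma_*e$ and $h=[e,f]$. Then $ih$ is real and $h(x)=0$. The eigenvalues of $h$ on $T_xZ$ are $(2c,c,\ldots,c)$ for some real $c\neq0$.
\end{lemma}

\begin{proof}
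We have $\sigma_*h=-h$, so $ih$ is real. Let $C$ be the twistor line through $x$. Vector fields tangent to $C$ act on its normal bundle $\CC^{2n}\otimes\cO(1)$ through $\mathfrak{sl}_2\oplus\mathfrak{gl}_{2n}$. The first component of $e$ is nilpotent and fixes $\sigma x$. Its second component is therefore its action on the normal space at $\sigma x$, which is zero. So the second components of $f$ and $h$ vanish as well. On $C$, the field $ih$ is a nonzero rotation with fixed points $x$ and $\sigma x$.
\end{proof}

\section{Circle actions on Fano twistor spaces}\label{sec:circle}

Let $Z$ be a Fano twistor space with $n\geq1$, with a nontrivial real circle action. This extends to an algebraic $\CC^*$-action. By \eqref{eq:pairing}, or \cite[Proposition 4.1]{GL}, the weights of $TZ$ along a fixed component $F$ have the form
\begin{equation}\label{eq:weights}
\mu,\quad \alpha_1,\ \mu-\alpha_1,\quad\ldots,\quad\alpha_n,\ \mu-\alpha_n,
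\end{equation}
where $\mu=\mu(F)$ is the weight of $L$. We denote by $N_w(F)$ the subbundle of weight $w$.

The \emph{cell} $A_F=\{z\mid\lim_{t\to0}t\cdot z\in F\}$ is a bundle of affine spaces over $F$, and its codimension is the number of negative weights \cite{BB}. If an orbit with stabilizer of order $w$ runs from $F$ to $F'$, then its closure has $L$-degree
\begin{equation}\label{eq:degree}
(\mu(F)-\mu(F'))/w.
\end{equation}
As $L$ is ample, the boundary of $A_F$ lies in cells with smaller $\mu$. So the union $Z_{>\mu}$ of the cells with $\mu(F)>\mu$ is open.

The component $Y$ with open cell is the \emph{source}, and $\sigma Y$ is the \emph{sink}. We put $\lambda=\mu(Y)$, so that $\mu(F)<\lambda$ for $F\neq Y$. Two consequences of \eqref{eq:weights} will be used repeatedly:
\begin{itemize}
\item We have $\lambda>0$, the weights at $Y$ lie in $[0,\lambda]$, and $N_\lambda(Y)$ has rank $\dim Y+1$.
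\item If $F$ has exactly one negative weight $-w$, then $\mu(F)\geq0$. The largest weight at $F$ is then $\mu(F)+w$, with multiplicity one.
\end{itemize}

A section $s$ of an equivariant bundle has \emph{weight} $\nu$ if $t\cdot s=t^\nu s$. Functions on a cell have weights $\leq0$.

\begin{lemma}\label{lem:estimate}
Let $s\neq0$ be a section of weight $\nu$ of an equivariant vector bundle $V$ on $A_F$. Then $\nu$ is at most the largest weight of $V|_F$. In case of equality, $s|_F\neq0$.
\end{lemma}

\begin{proof}
The first nonzero Taylor coefficient of $s$ along $F$ is a section of weight $\nu$ of $V|_F\otimes\mathrm{Sym}^jN_{F/A_F}^*$, and $N_{F/A_F}^*$ has negative weights.
\end{proof}

Suppose that $A_F$ has codimension one, with negative weight $-w$. Let a rational vector field of weight $\nu$ be regular on $Z_{>\mu(F)}$, with a pole of order $p\geq1$ along $A_F$. Applying the lemma to its leading coefficient gives
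\begin{equation}\label{eq:pole}
\nu\leq\mu(F)+w-pw.
\end{equation}

\begin{proposition}\label{prop:extension}
Restriction to $Y$ is an isomorphism from the space of holomorphic vector fields of weight $\lambda$ on $Z$ to $H^0(Y,N_\lambda(Y))$.
\end{proposition}

\begin{proof}
It is injective by Lemma \ref{lem:estimate}. The functions on $A_Y$ form a graded $\cO_Y$-algebra, locally a polynomial algebra on generators of degree at most $\lambda$. Its indecomposables of degree $\lambda$ are $N_\lambda(Y)^*$. A section of $N_\lambda(Y)$ therefore defines a derivation of degree $-\lambda$, that is, a vector field of weight $\lambda$ on $A_Y$. Now add the other cells in order of decreasing $\mu$. By \eqref{eq:pole} no pole appears in codimension one, so the field extends to $Z$.
\end{proof}

\section{Actions with an isolated source}\label{sec:isolated}

We recall the theorem of Kobayashi and Ochiai \cite{KO}. If $V$ is a projective manifold of dimension $d$ and $-K_V=rA$ with $A$ ample, then $r\leq d+1$. If $r=d+1$, then $V=\PP^d$, and if $r=d$, then $V$ is a quadric.

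\begin{proposition}\label{prop:isolated}
If the source is a point $x$, then $Z$ is the twistor space of a Wolf space.
\end{proposition}

\begin{proof}
If $Z=\PP^{2n+1}$, then the twistor lines are the real lines and $M=\HH P^n$. We exclude this case.

\emph{Step 1: an action of $\SU(2)$.} The fields of weight $\lambda$ form a line $\CC e$, by Proposition \ref{prop:extension}. The twistor line $C$ through $x$ is a component of the fixed set of $\ZZ_\lambda\subset S^1$, so $e$ is tangent to $C$. The weights at $\sigma x$ lie in $[-\lambda,-1]$, so $e$ and its linearization vanish there. Thus $e$ is adapted at $x$.

With $f,h$ as in Lemma \ref{lem:adapted}, the field $[h,e]$ has weight $\lambda$, so it lies in $\CC e$. Hence $e,f,h$ span a copy of $\mathfrak{sl}_2$ acting faithfully on $C$, and its real form is $\mathfrak{su}(2)$. We replace the circle by the diagonal circle of this $\SU(2)$. Its source is $x$, with weights $(2,1,\ldots,1)$, and $e,f$ have weights $2,-2$. The open cell is $A=\CC^{2n+1}$, with coordinates $\tau,z_1,\ldots,z_{2n}$ of weights $-2,-1,\ldots,-1$, and $e=\partial_\tau$.

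\emph{Step 2: the boundary divisor.} Let $s$ be a section of weight $2$ that trivializes $L|_A$. It is holomorphic on $Z$, because a high power of $L$ has an eigensection that is nonzero at $x$. By Lemma \ref{lem:estimate} it vanishes on all other cells.

The divisor of $s$ is reduced. Indeed, deformations of a twistor line through any given point fill an open set, so every prime divisor has positive degree on twistor lines. A multiple component would thus make $L$ divisible by two, and then $Z=\PP^{2n+1}$ by \cite{KO}.

In particular, no component with $\mu(F)=0$ has $-1$ as its only negative weight. For then Lemma \ref{lem:estimate} would force $s$ to vanish to second order along $A_F$.

\emph{Step 3: an open orbit.} Let $F_1,\ldots,F_l$ be the components with $\mu=1$ whose cells have codimension one. By \eqref{eq:degree} their negative weight is $-1$. We claim that taking polar parts gives an isomorphism
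\begin{equation}\label{eq:cousin}
\langle z_1,\ldots,z_{2n}\rangle\longrightarrow\bigoplus_jH^0(F_j,N_{-1}(F_j)).
\end{equation}
The local cohomology of $\cO_Z$ along $A_F$ is filtered by the cohomology of $\mathrm{Sym}\,N_{>0}^*\otimes\mathrm{Sym}\,N_{<0}\otimes\det N_{<0}$ on $F$, shifted by the codimension. Its part of weight $-1$ vanishes unless $-1$ is the only negative weight at $F$. By Step 2 this happens only for the $F_j$. Since $H^*(Z,\cO_Z)=\CC$, the long exact sequences of local cohomology give \eqref{eq:cousin}.

A point $q\in F_j$ is not fixed by $\SU(2)$, since $\mu(F_j)\neq0$. There is no weight $-2$ at $q$, so $f(q)=0$, and therefore $e(q)\neq0$. Thus $e$ trivializes the line bundle $N_2(F_j)$.

By \eqref{eq:pole} and Lemma \ref{lem:estimate}, the field $\partial_{z_i}$ has at most a simple pole along $A_{F_j}$, determined by a section of $N_2(F_j)\otimes N_{-1}(F_j)$. By \eqref{eq:cousin} there is a linear form $z$ such that $\partial_{z_i}-ze$ has no pole along any $A_{F_j}$. By \eqref{eq:pole} it has no further poles. These fields, together with $e$, span $T_xZ$. So the orbit $O$ of $x$ under $G=\Aut^0(Z)$ is open. It contains $A$, and, being the only open orbit, also $\sigma A$.

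\emph{Step 4: homogeneity.} Let $s'$ be the conjugate of $s$ under $\sigma$. Its divisor $D'$ is reduced, with complement $\sigma A$. The polynomial $s'/s$ on $A$ has weight $-4$ and is nonzero on $C$. Hence it vanishes to order two at $x$, with quadratic part a nonzero multiple of $\tau^2$.

Call a smooth rational curve \emph{balanced} if its normal bundle is $\cO(1)^{2n}$. We claim that a balanced curve $C_0$ through $x$ meets $D'$ only in $x$. Otherwise $C_0\subset D'$, because $L\cdot C_0=2$. The deformations $C_b$ of $C_0$ through $x$ are parametrized by a polydisc $U$ of dimension $2n$. The evaluation map $U\times\PP^1\to Z$ sends $U\times\{0\}$ to $x$ and is a local isomorphism elsewhere. The pullback of $s'$ is $\kappa(b)w^2$, where $w$ is the coordinate on $\PP^1$. Up to a unit, $\kappa(b)$ is the square of the value of $d\tau$ on the tangent vector of $C_b$ at $x$. As $\kappa(0)=0$, the divisor $D'$ is not reduced, a contradiction.

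Let $q\in Z$. Deforming the twistor line through $q$, we find a balanced curve through $q$ and a point $gx\neq q$, with $g\in G$. By the claim, $g^{-1}q\in\sigma A\subset O$. Hence $Z=O$.

\emph{Step 5: the real form.} Now $G$ is semisimple. Its Lie algebra is graded by the weights $-2,\ldots,2$, with $\mfg_2=\CC e$ and $\mfg_{-2}=\CC f$. A field of weight $1$ vanishing at $x$ has the form $ze$, and by \eqref{eq:cousin} it is holomorphic only if $z=0$. So the isotropy algebra at $x$ is $\mfg_{\leq0}$, which is the stabilizer of $\CC f$. Thus $f$ is a highest root vector of a simple ideal. Any other simple ideal would lie in $\mfg_0$ and act trivially. So $\mfg$ is simple and $Z=G\cdot[f]\subset\PP(\mfg)$. Moreover $L=\cO(1)$, and $s'$ is a multiple of the Killing form $\langle f,\cdot\rangle$.

Applied to translates of twistor lines, Step 4 gives $\langle v,\sigma v\rangle\neq0$ for all $[v]\in Z$. So the real form of $G$ preserves a Hermitian metric on $L$, and hence a volume form on $Z$. It is therefore compact, since a split one-parameter subgroup would expand volume at its source. This compact group is transitive on $Z$, and the twistor lines are the translates of the orbit $C$ of a highest root $\SU(2)$. This is the twistor fibration of a Wolf space \cite{Wo}.
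\end{proof}

\section{Actions of bandwidth two}\label{sec:two}

We say that the action has \emph{bandwidth two} if $\lambda=1$. Then $\dim Y=n\geq1$. This section proves the following.

\begin{proposition}\label{prop:two}
If the action has bandwidth two, then some holomorphic vector field of weight $1$ is adapted at a point of $Y$.
\end{proposition}

For $b_2(Z)>1$ this follows from Theorem \ref{thm:b2} and Example \ref{ex:flag}. From now on let $b_2(Z)=1$.

\subsection{The flop}
Write $Y_+=Y$ and $Y_-=\sigma Y$, with normal bundles $N_\pm$ of rank $n+1$. The open cell is the total space of $N_+$. Every other fixed component $S$ has $\mu(S)=0$. It is therefore a union of twistor lines, and is itself a Fano twistor space. Its nonzero weights are $\pm1$, by \eqref{eq:degree}. We write
\[
\dim S=2m+1,\qquad a=\operatorname{rank}N_{\pm1}(S)=n-m.
\]
By the cell decomposition, $b_2(Z)=1$ implies that $b_2(Y)=1$ and that $a\geq2$ for every $S$. Put
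\[
\cE=N_+^*\otimes L\ \text{ on }Y,\qquad \cG=N_{-1}(S)^*\otimes L\ \text{ on }S.
\]
From \eqref{eq:pairing} we obtain
\begin{equation}\label{eq:smooth}
\cE\simeq\cO\oplus TY,\qquad N_1(S)\simeq\cG.
\end{equation}
Since $\sigma$ maps $N_1(S)$ antilinearly to $N_{-1}(S)$, it follows that
\begin{equation}\label{eq:sigma}
\ch(\cG)\exp(-c_1(L)/2)\ \text{ is invariant under }\sigma^*.
\end{equation}

The spaces $X_\pm=\PP(N_\pm)$ are the two geometric quotients of $Z$. Let $L_\pm$ be the pullback of $L|_{Y_\pm}$, and let $D=L_\pm+\cO_{\PP(N_\pm)}(1)$ be the bundle to which $L$ descends. Thus $X_+=\PP(\cE^*)$ with $D=\cO(1)$. We use the standard description of the passage from $X_+$ to $X_-$, see \cite{Th, ORSW2}.
\begin{enumerate}
\item The orbits ending in $S$ form a submanifold $P_S=\PP(\cG^*)$ of $X_+$. On it, $L_+=\cO(1)$ and $D$ is the pullback of $L|_S$. Its normal bundle is $N_1(S)\otimes\cO(D-L_+)$.
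\item $D$ is nef. The curves of $D$-degree zero in $X_+$ are those contained in the fibres of the maps $P_S\to S$.
\item The blow-up $W$ of $X_+$ along all the $P_S$ is also the corresponding blow-up of $X_-$. The exceptional divisor $E$ and the pullback of $D$ are the same for both.
\end{enumerate}
In particular, $\cE$ and $\cG$ are nef. Off $E$, the bundles $\cO_{\PP(N_\pm)}(1)$ are inverse to each other. Comparing degrees on the fibres of $E\to\bigsqcup P_S$ gives
\begin{equation}\label{eq:flop}
L_++L_-=2D-E\quad\text{on }W.
\end{equation}

The twistor line $C$ through $x\in Y_+$ is an orbit closure, and so defines a point of $W$. Evaluation $H^0(N_C)\to N_{C,x}\oplus N_{C,\sigma x}$ is an isomorphism. Taking invariant parts, we see that
\begin{equation}\label{eq:etale}
W\to Y_+\times Y_-\ \text{ is a local isomorphism at every such }C.
\end{equation}

Let $x\in Y_+$ be general, and let $\PP^n_x$ be the fibre of $X_+$ over $x$, with hyperplane class $H=D|_{\PP^n_x}$. Its intersection $B_x$ with $\bigsqcup P_S$ is smooth, possibly empty or disconnected. The fibre of $W$ over $x$ is the blow-up $\widetilde\PP_x$ of $\PP^n_x$ along $B_x$. By \eqref{eq:flop} and \eqref{eq:etale} we obtain a generically finite surjection
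\[
\varphi_x:\widetilde\PP_x\to Y_-,\qquad\varphi_x^*L=2H-E.
\]
So $Y_\pm$ are unirational with $b_2=1$, hence Fano. Our goal is the following.

\begin{proposition}\label{prop:birational}
For general $x$, the set $B_x$ lies in a hyperplane and $\varphi_x$ is birational.
\end{proposition}

We first settle the case $Y\cong\PP^n$. We have $E\cdot D^{2n-1}=0$, since $\dim S\leq2n-3$. So \eqref{eq:flop} and the symmetry $\sigma$ give $L_+\cdot D^{2n-1}=D^{2n}$. By \eqref{eq:smooth}, $\cE$ has the Chern classes of $\cO(1)^{n+1}$. Hence $D^{2n}=\binom{2n}{n}$ and $\cO_Y(1)\cdot D^{2n-1}=\frac12\binom{2n}{n}$, so that $L|_Y=\cO(2)$. Then there is no $S$, because lines in the fibres of $P_S\to S$ have $L_+$-degree one. Thus $B_x=\emptyset$ and $\varphi_x$ is a linear isomorphism.

For the rest of the proof we assume $Y\not\cong\PP^n$. By Lazarsfeld \cite{La}, a smooth image of $\PP^n$ of positive dimension is again $\PP^n$. So $B_x\neq\emptyset$.

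\subsection{Lines in the source}
It follows that $Y$ is covered by \emph{lines}, that is, rational curves of $L$-degree one. Thus $\Pic Y=\ZZ L$, and by \cite{KO}
\[
-K_Y=rL,\qquad\delta:=n-r\geq0.
\]
Let $\cK$ be the space of lines with a marked point mapping to the general point $x$. These lines are free, so $\cK$ is smooth and projective of pure dimension $r-2$. They are immersed at $x$, and the \emph{tangent map} $\cK\to\PP(T_xY)$ is a finite morphism \cite[Theorems 3.3 and 3.4]{Ke}. It is birational onto its image \cite[Theorems 1 and 2]{HM}. Let $\psi$ be the pullback of the hyperplane class to $\cK$.

Let $B$ be a component of $B_x$, contained in $P_S$. Then $\dim B=m$, and by \eqref{eq:smooth} its normal bundle in $\PP^n_x$ satisfies
\begin{equation}\label{eq:normal}
N_B(-1)\simeq\cG|_B,\qquad c_1(TB)=(m+1)H-c_1(\cG).
\end{equation}
Let $\cT=T_{P_S/S}|_B$, so that $0\to\cO\to\cG^*|_B\to\cT\to0$. Then $I_B=\PP(\cT)$ has dimension $n-2$. It parametrizes the lines in fibres of $P_S\to S$ with a marked point in $B$. Projecting these lines to $Y$ defines
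\[
\rho:I=\bigsqcup_BI_B\to\cK,\qquad\rho^*\psi=\cO_{\PP(\cT)}(1).
\]
Since the projected lines are immersed at $x$, the map $B\to S$ is an immersion.

\begin{lemma}\label{lem:lines}
The map $\rho$ is surjective, and its fibres are linear subspaces of $\PP^n_x$. Over each component of $\cK$ the general fibre has dimension $\delta$, and $\dim I\times_\cK I=n-2+\delta$.
\end{lemma}

\begin{proof}
By (2) above, the fibre over $\ell$ consists of the lifts of $\ell$ to $X_+$ of $D$-degree zero. As $\cE$ is nef, this is the linear space $\PP(H^0(\ell,\cE^*))$. It is nonempty, since $\chi(\ell,\cE^*)=\delta+1$.

Locally on $\cK$, represent the cohomology of $\cE^*$ on the lines by a map $\alpha:K^0\to K^1$ of vector bundles. Then $I$ is the zero set of $\alpha$ in $\PP(K^0)$, and its expected dimension is $r-2+\delta=n-2$. On a line in a fibre of $P_S\to S$, the normal bundle of $P_S$ is $\cO(-1)^a$. So such a line has no first order deformation out of $P_S$. Hence the zero scheme of $\alpha$ has the same tangent spaces as $I$, and is cut out transversally.

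This means that for every nonzero $s\in H^0(\ell,\cE^*)$, the map
\[
T_\ell\cK\to H^1(\ell,\cE^*),\qquad w\mapsto d\alpha(w)s,
\]
is onto. Equivalently, the bilinear map $H^0\times(H^1)^*\to T_\ell^*\cK$ has no zero divisors. Suppose $h^1=j\geq1$, so that $h^0=\delta+1+j$. The projectivized kernel of the map on $H^0\otimes(H^1)^*$ misses the Segre variety. So $d\alpha$ has rank at least $h^0+h^1-1=\delta+2j$. The locus $\{h^1=j\}$ is tangent to the kernel of $d\alpha$, and hence has codimension at least $\delta+2j$. Its preimage in $I\times_\cK I$ has dimension at most $n-2$. The preimage of the dense open set $\{h^1=0\}$ has dimension $n-2+\delta$.
\end{proof}

In particular the components of $B_x$ correspond bijectively to components $\cK_B=\rho(I_B)$ of $\cK$.

\subsection{Degeneracy}
Put $\cN=N_B^*(1)$. The conormal variety $\PP(\cN)$ maps onto the dual variety $B^*$ by means of $\cO(1)$. By \eqref{eq:normal} we have
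\begin{equation}\label{eq:chern}
c(\cN)=c(\cT).
\end{equation}
No holomorphic map relates these two bundles. But \eqref{eq:chern} transfers every property that can be read off from cohomology rings.

\begin{lemma}\label{lem:dual}
The dual variety $B^*$ has dimension $r-1$ and degree $\psi^{r-2}\cdot\cK_B$.
\end{lemma}

\begin{proof}
By \eqref{eq:chern}, the number $\cO(1)^{j+1}H^{n-2-j}$ on $\PP(\cN)$ equals $\psi^jH^{n-2-j}$ on $I_B$. By Lemma \ref{lem:lines} this vanishes for $j>r-2$, and equals $\psi^{r-2}\cdot\cK_B$ for $j=r-2$. By biduality, the general fibre of $\PP(\cN)\to B^*$ is a linear space.
\end{proof}

\begin{lemma}\label{lem:lefschetz}
Let $V\to V'$ be a morphism of projective varieties, with $V$ smooth of dimension $d$. Let $\eta$ be the pullback of an ample class, and let $\delta\geq0$. Then $\dim V\times_{V'}V\leq d+\delta$ if and only if multiplication by $\eta^s$ is injective on $H^j(V,\QQ)$ whenever $j+s\leq d-\delta$.
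\end{lemma}

\begin{proof}
Assume the dimension bound. By the decomposition theorem, the direct image of $\QQ_V[d]$ is a sum of shifted perverse sheaves $\mathcal P_b[-b]$ with $|b|\leq\delta$. By the hard Lefschetz theorem for these, $\eta^s$ is injective on $H^l(V',\mathcal P_b)$ for $l\leq-s$; see \cite[Section 2.1]{dCM}. The summands of $H^j(V)$ have $l=j-d-b\leq j-d+\delta$, which gives the injectivity.

If the bound fails, there is a subvariety of $V$ of dimension $b+c$ whose image has dimension $b$, with $b+2c>d+\delta$. Its class is nonzero, has degree $j=2(d-b-c)$, and is killed by $\eta^{b+1}$. But $j+b+1\leq d-\delta$.
\end{proof}

\begin{lemma}\label{lem:degenerate}
If $r\geq2a$, then $B$ lies in a hyperplane.
\end{lemma}

\begin{proof}
The strict transforms of secant lines of $B$ have degree $\leq0$ for $2H-E$, so $\varphi_x$ contracts them. Hence the secant variety of $B$ is not all of $\PP^n_x$. For a general point $p\in\PP^n_x$, evaluation at $p$ is therefore a surjection $\cN\to\cO$. Its kernel $\cN'$ has the same rank and Chern classes as $\cT$. By Lemmas \ref{lem:lines} and \ref{lem:lefschetz}, the variety
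\[
\Phi=\PP(\cN')\times_{(\PP^n_x)^*}\PP(\cN')
\]
has dimension at most $n-2+\delta$. Its points are triples $(b,b',\Lambda)$, where $\Lambda$ is a hyperplane through $p$ tangent to $B$ at $b$ and $b'$.

By Terracini's lemma, a general pair $(b,b')$ has a common tangent hyperplane. So, without the condition $p\in\Lambda$, there is an irreducible projective variety of such triples that maps onto $B\times B$. If $B$ lies in no hyperplane, then $\Lambda$ is not constant on this variety. The condition $p\in\Lambda$ then cuts out a nonempty divisor. Thus $2m-1\leq n-2+\delta$, which says $r\leq2a-1$.
\end{proof}

Suppose now that $\delta>0$. Let $\gamma$ be a line in a general fibre of $I_B\to\cK_B$, and put $g=\deg\cG|_\gamma\geq0$. By \eqref{eq:normal},
\[
c_1(TI_B)=(m+1)H-2c_1(\cG)+(a-1)\psi.
\]
Its degree on $\gamma$ is $\delta+1$. Hence
\begin{equation}\label{eq:g}
\delta=m-2g,\qquad r=a+2g.
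\end{equation}

If $b_2(S)=1$, then \eqref{eq:sigma} gives $c_1(\cG)=\frac a2D$, so $2g=a$. Otherwise $S$ is the flag manifold, by Theorem \ref{thm:b2}. Let $u,v$ be its two hyperplane classes, so that $D=u+v$ and $\sigma^*u=-v$. We name them so that $u\cdot\gamma=0$. Then \eqref{eq:sigma} gives
\[
c_1(\cG)=(a-g)u+gv.
\]
Let $q:S\to P=\PP^{m+1}$ be the $\PP^m$-bundle defined by $u$. The next two lemmas deal with this case.

\begin{lemma}\label{lem:gpositive}
If $\delta>0$ and $S$ is the flag manifold, then $g\geq1$.
\end{lemma}

\begin{proof}
Suppose $g=0$, so that $r=a$. The nef bundle $\cG$ is trivial on all lines in the fibres of $q$, so $\cG=q^*\cG'$ for a bundle $\cG'$ on $P$. Then $P_S\to Y$ factors through a generically finite map $\theta:Y'=\PP(\cG'^*)\to Y$. As $-K_{Y'}=aL+(m+2-a)u$, its ramification divisor has class $(a-m-2)u$. This divisor is nonzero, since $Y$ is simply connected and $b_2(Y')=2$. So $a>m+2$, and $\theta$ is \'etale on the preimage $Y^\circ$ of a dense open set $P^\circ\subset P$.

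The manifold $Y^\circ\times_YY^\circ$ has pure dimension $n$ and is proper over $P^\circ\times P^\circ$. Take one of its components, and let $F$ be a component of a general fibre over the image. Then $\dim F\geq a-m-2>0$. By generic smoothness, the first projection immerses $F$ with trivial normal bundle in a fibre $\PP^{a-1}$ of $Y'\to P$. As $T\PP^{a-1}$ is ample, $\dim F=a-1$. So the image of each component in $P^\circ\times P^\circ$ has dimension $m+1$. Hence the image in $Y$ of a general fibre $\PP^{a-1}$ meets the images of only finitely many fibres over $P^\circ$.

Let $\ell\subset Y$ be the image of a general line in a general fibre. It avoids the set of codimension at least two over which $\theta$ is not finite and flat. So every component of $\theta^{-1}(\ell)$ dominates $\ell$ and meets $Y^\circ$, and hence maps to a point of $P$. Then $\theta_*u\cdot\ell=0$, although $\theta_*u$ is ample.
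\end{proof}

\begin{lemma}\label{lem:flag}
If $\delta>0$ and $S$ is the flag manifold, then either $2g=a$, or $g=1$ and $a=m$.
\end{lemma}

\begin{proof}
By \eqref{eq:g} and Lemma \ref{lem:gpositive}, $m\geq3$. Write $p_2=2\ch_2$ and $\cF=\cG(-u)$. By \eqref{eq:sigma} the Chern classes of $\cF$ are $\sigma^*$-invariant. So
\[
c_1(\cF)=g(v-u),\qquad p_2(\cF)=\alpha(u-v)^2+\beta uv
\]
for some numbers $\alpha,\beta$. On $B$, modulo trivial bundles, \eqref{eq:normal} and the two projections of $P_S$ give the following identities in topological $K$-theory:
\begin{equation}\label{eq:K}
TB=\cO(D)^{n+1}-\cG(D),\qquad TS=TB-\cG^*.
\end{equation}
As $p_2(TS)=(m+2)(u^2+v^2)-D^2$, we get $p_2(\cG)+Dc_1(\cG)=(m+2)uv$ on $B$. Expanding this gives, in $H^4(B,\QQ)$,
\begin{equation}\label{eq:relation}
(\alpha+g)v^2+(\beta-2\alpha+2g+a-m-2)uv+(\alpha+2a-3g)u^2=0.
\end{equation}

Let $d$ be the dimension of the image of $B\to P$, and let $F$ be a component of a general fibre. It is immersed in a fibre $\PP^m$ of $q$, and $c_1(TF)=(m+1-g)v$. By \cite{KO}, $\dim F\geq m-g\geq2$. Also $d\geq1$, since otherwise $F=\PP^m$ and $g=0$. Restricting \eqref{eq:relation} to $F$, and then multiplying it by $u^{d-1}v^{m-d-1}$, we find
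\[
\alpha=-g,\qquad\beta=m+2-a-4g.
\]
If $d\geq2$, then $u^2\neq0$ on $B$, and \eqref{eq:relation} gives $a=2g$.

Let $d=1$. Then $F$ is an immersed hypersurface in $\PP^m$ whose normal bundle has class $gv$. So $p_2(TF)=(m+1-g^2)v^2$. But \eqref{eq:K} gives $p_2(TF)=(m+1-g)v^2$. Hence $g=1$ and $\beta=m-2-a$.

The image of $P_S$ in $Y\times P$ has dimension $n+1$. So all monomials of degree $n+2$ in $u$ and $\zeta=L_+-u$ vanish on $P_S$. Let $s_j$ be the direct image on $S$ of $\zeta^{a-1+j}$, which is the $j$-th Segre class of $\cF$. Then $s_ju^{m+3-j}=0$. The ring $H^*(S,\QQ)$ is free over $\QQ[u]/(u^{m+2})$, so $s_j\in\langle u^j,u^{j-1}v\rangle$. By $\sigma^*$-invariance, also $s_j\in\langle v^j,uv^{j-1}\rangle$.

The relations of $H^*(S,\QQ)$ are generated by $u^{m+2}$ and $\sum_i(-1)^iu^iv^{m+1-i}$. As $m\geq3$, the two subspaces meet only in zero for $3\leq j\leq m+2$, so these $s_j$ vanish. Further, $s_1=v-u$ and $s_2=\frac12(c_1(\cF)^2+p_2(\cF))=\frac\beta2uv$. The direct image of the equation $(\zeta+u)^{n+1}=L_+^{n+1}=0$ now reads
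\[
\Bigl(\binom{n+1}{a}+\frac\beta2\binom{n+1}{a+1}\Bigr)u^{m+1}v=0.
\]
So $\beta=-2(a+1)/(m+1)$. Together with $\beta=m-2-a$ this gives $(m-1)(a-m)=0$.
\end{proof}

\begin{lemma}\label{lem:connected}
The set $B_x$ is connected and lies in a hyperplane. The image of the tangent map is irreducible and is not a linear space.
\end{lemma}

\begin{proof}
If $\delta=0$, then $Y$ is a quadric, and $n\geq3$ as $b_2(Y)=1$. So $\cK$ is an irreducible quadric and $B=B_x$ is connected. By Lemma \ref{lem:dual}, $B^*$ is a quadric hypersurface. Hence $B$ is a quadric, whose span has dimension $m+1<n$.

Let $\delta>0$, and let $B$ be a component. We have shown that one of two cases occurs.
\begin{itemize}
\item $2g=a$. Then $r=2a$ and $m>a$ by \eqref{eq:g}, and $B$ lies in a hyperplane by Lemma \ref{lem:degenerate}.
\item $g=1$ and $a=m$. Then $n=2m$ and $r=m+2$. The class of the ramification divisor of $\varphi_x$ contains $H$ with coefficient $2r-n-1=3$. It contains the exceptional divisor over $B$ with coefficient $-(r-a+1)=-3$. So a cubic form has multiplicity three along $B$. The triple points of a cubic form lie in a hyperplane.
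\end{itemize}
In both cases $\dim B\geq n/2$. Any two components would meet, so $B_x=B$ and $\cK$ is connected. As $g\geq1$, \eqref{eq:normal} shows that $B$ is not linear. Hence $\psi^{r-2}\cdot\cK=\deg B^*>1$, and this number is the degree of the image of the tangent map.
\end{proof}

\subsection{The vector field}
We use the following rigidity theorem, in much the same way as it is used in \cite{HM} for maps from homogeneous spaces.

\begin{theorem}[{\cite[Theorem 3]{HM}}]\label{thm:HM}
Let $V$ be a Fano manifold of Picard number one with a family of minimal rational curves whose tangent map at a general point has nonlinear image. Let $\varphi_t:V'\to V$ be a holomorphic family of generically finite surjections from a projective manifold. Then for small $t$ there are automorphisms $g_t$ of $V$ with $\varphi_t=g_t\circ\varphi_0$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:birational}]
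By Lemma \ref{lem:connected}, $B_x$ lies in a hyperplane, and Theorem \ref{thm:HM} applies to $Y$ and to its conjugate $Y_-$. The translations of the complement $\CC^n$ of the hyperplane fix $B_x$ pointwise, so they act on $\widetilde\PP_x$. Suppose that $\varphi_x(p)=\varphi_x(p+w)$ with $p\in\CC^n$ and $w\neq0$. Compose $\varphi_x$ with the translations by $tw$. The theorem gives $\varphi_x(p+tw)=\varphi_x(p+w+tw)$ for small $t$, hence for all $t$. So the fibre through $p$ is infinite. As $\varphi_x$ is generically finite, it is birational.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:two}]
By symmetry, for general $y\in Y_-$ the set $B_y\subset\PP^n_y$ lies in a hyperplane, and $\varphi_y:\widetilde\PP_y\to Y_+$ is birational. The spans of the $B_y$, together with the fibres over the nongeneral $y$, lie in a proper algebraic subset of $X_-$. By \eqref{eq:etale}, the twistor lines that meet $Y$ form a totally real submanifold of $X_-$ of maximal dimension. So one of them, $C$, lies outside this subset. Let $x$ and $y=\sigma x$ be its fixed points.

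Choose a linear form on $\PP^n_y$ that vanishes on $B_y$ but not at the point $C$. It is a section of $H-E$ on $\widetilde\PP_y$. By \eqref{eq:flop},
\[
H-E=L_+-D=\cO_{\PP(N_+)}(-1)\subset\varphi_y^*N_+.
\]
As $\varphi_y$ is birational, this section is the pullback of some $\xi\in H^0(Y,N_+)$, and $\xi(x)\neq0$. Let $e$ be the extension of $\xi$ given by Proposition \ref{prop:extension}. On the open cell $N_+$ it is fibrewise translation by $\xi$.

Each point of $\PP^n_y\setminus B_y$ is an orbit closure from $Y_+$ to $y$. By construction, $\xi$ is tangent to this curve at its initial point. So $e$ is tangent to all these curves, including $C$, and on each of them it vanishes to second order at $y$. Their tangents at $y$ span the normal space of $Y_-$. Also $e$ vanishes on $Y_-$, where there is no positive weight. Hence $e$ vanishes to second order at $y$, and is adapted at $x$.
\end{proof}

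\section{The main result}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:fano}, $Z$ is Fano, so its real automorphisms form a real linear algebraic group. Let $T$ be a maximal compact torus of this group. It is nontrivial by assumption. Choose a circle in $T$ with the same fixed points as $T$, and let $Y$ be its source, with weight $\lambda$. By Proposition \ref{prop:isolated} it suffices to show that $Y$ is a point. Suppose that $k=\dim Y\geq1$.

The group $\ZZ_\lambda\subset S^1$ fixes the twistor lines through $Y$ pointwise. So the component $Z'$ of its fixed set that contains $Y$ is a Fano twistor space. It has dimension $2k+1$, and the normal bundle of $Y$ in $Z'$ is $N_\lambda(Y)$. The action of $S^1/\ZZ_\lambda$ on $Z'$ has bandwidth two. By Proposition \ref{prop:two}, there is a vector field of top weight on $Z'$ that is adapted at some $x\in Y$. By Proposition \ref{prop:extension}, applied to $Z'$ and to $Z$, it is the restriction of a vector field $e$ of weight $\lambda$ on $Z$.

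By \eqref{eq:pairing}, $N_\lambda(Y)\simeq L\oplus(T^*Y\otimes L)$, so $T$ acts on $N_\lambda(Y)$ by a single character. Hence $e$ is an eigenvector of $T$, and $h=[e,\sigma_*e]$ is $T$-invariant. By Lemma \ref{lem:adapted}, applied to $Z'$, the real field $ih$ vanishes at $x$ and has nonzero imaginary eigenvalues on $T_xY$. So the elliptic part of its real Jordan decomposition acts nontrivially on $T_xY$. This elliptic part commutes with $T$ and generates a relatively compact group. By maximality it lies in the Lie algebra of $T$. But $T$ fixes $Y$ pointwise, a contradiction.
\end{proof}

\begin{corollary}\label{cor:gkm}
Let $M$ be a compact quaternionic manifold of dimension at least eight with K\"ahler twistor space. Then every nontrivial torus action on $M$ by quaternionic automorphisms is isomorphic to an isometric action on a Wolf space. In particular, if the action is of GKM type, then its GKM graph, with the quaternionic structure defined in \cite{GL}, is that of such an action.
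\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}, $M$ is a Wolf space. By the proof of Proposition \ref{prop:isolated}, its connected automorphism group is its connected isometry group, unless $M=\HH P^n$. In that case it is $\mathrm{PGL}(n+1,\HH)$, in which every compact torus is conjugate to a group of isometries.
\end{proof}

\begin{remark}
Every Wolf space occurs in Corollary \ref{cor:gkm}. Even for GKM$_3$ actions there are more examples than the two families $\HH P^n$ and $\Gr_2(\CC^n)$ listed in \cite{GL}. The isotropy weights of $\SO(8)/\SO(4)\times\SO(4)$ are $e_i\pm e_j$ with $i\in\{1,2\}$ and $j\in\{3,4\}$, and any three of them are linearly independent. Its Euler characteristic is $12$, while $\HH P^4$ and $\Gr_2(\CC^6)$ have Euler characteristics $5$ and $15$. The classification in \cite{GL} is not used above.
\end{remark}

\end{document}
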